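\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\newcommand\RR{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand{\E}{\text{\rm e}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Two-sided non-collapsing without concavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study closed embedded hypersurfaces whose normal speed is a positive, increasing, degree one homogeneous function of the principal curvatures, defined on a convex cone. We prove that, as long as the curvatures stay away from the boundary of the cone, each point is touched from both sides by spheres with curvature at most a multiple of the speed. Neither the speed nor the hypersurface is required to be convex, and the speed need not be concave. In particular we obtain interior non-collapsing for convex speeds, exterior non-collapsing for concave speeds, and both for surfaces moving by arbitrary speeds of this type. At points of high curvature the constant depends only on the speed and the cone, and a local curvature estimate holds. The proof rests on the observation that the exterior of a pinched solution fills out its local convex hulls at a definite rate.
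\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper $X:M^n\times[0,T)\to\RR^{n+1}$, $n\geq2$, is a smooth family of embeddings of a closed connected manifold which solves
\begin{equation}\label{eq:flow}
\frac{\partial X}{\partial t}=-F\nu .
\end{equation}
Here $\nu$ is the outward unit normal of $M_t=X(M,t)$. The speed $F$ is a smooth, symmetric, positive function of the principal curvatures on an open, symmetric, convex cone $\Gamma\subset\RR^n$. It is homogeneous of degree one and satisfies $\partial F/\partial\kappa_i>0$. We write $A$ for the second fundamental form and $H$ for the mean curvature. Our aim is to show that such flows are non-collapsing on both sides, with no condition on the second derivatives of $F$.

Non-collapsing is measured by the following quantities, introduced by Andrews, Langford and McCoy \cite{ALM}.

\begin{definition}
For $x\neq y$ in $M$ let
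$$
Z(x,y,t)=\frac{2\langle X(x,t)-X(y,t),\nu(x,t)\rangle}{|X(x,t)-X(y,t)|^2}.
$$
The \emph{interior} and \emph{exterior sphere curvatures} are $\overline Z(x,t)=\sup_{y\ne x}Z(x,y,t)$ and $\underline Z(x,t)=\inf_{y\ne x}Z(x,y,t)$.
\end{definition}

The bound $\overline Z\leq CF$ (interior non-collapsing) says that a ball of radius $1/(CF)$ touches $M_t$ from the inside at each point. The bound $\underline Z\geq-CF$ (exterior non-collapsing) says the same for the outside.

For mean convex mean curvature flow, such estimates go back to White \cite{White00,White03} and Sheng and Wang \cite{SW}, and Andrews \cite{A12} proved both by the maximum principle. The main theorem of \cite{ALM} states that $\overline Z$ is a subsolution of the linearized flow when $F$ is concave, and that $\underline Z$ is a supersolution when $F$ is convex. This gives the interior estimate in the first case and the exterior estimate in the second. These one-sided estimates were extended to space forms in \cite{AHLW} and made asymptotically sharp in \cite{Brendle,BrendleHung,LL}.

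Much less is known about the other side. Andrews and Langford \cite{AL} proved the exterior estimate for inverse-concave speeds, but only for convex hypersurfaces. Langford and Lynch \cite[Section 1.3]{LL} pointed out that mean curvature flow was the only flow of non-convex hypersurfaces known to be non-collapsing on both sides. Recently Sheng and Zhu \cite{SZ1} gave a criterion on $F$ for a prescribed exterior bound to be preserved. They verified it for $F=H-\eps|A^\circ|^2/H$ on the cone $|A^\circ|<H$, where $A^\circ$ is the trace-free part of $A$ and $\eps$ is small depending on the initial hypersurface. They also showed that a speed which satisfies their criterion for every initial bound must be convex. In \cite{SZ2} they proved interior non-collapsing, without concavity, for convex ancient solutions which sweep out all of space.

We will assume only the usual uniform parabolicity condition:
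\begin{equation}\label{eq:cone}
\text{the principal curvatures lie in a closed cone $\Gamma_0$ with $\Gamma_0\setminus\{0\}\subset\Gamma$.}
\end{equation}
We prove the following.

\begin{theorem}\label{thm:main}
There is a constant $C=C(n,F,\Gamma_0)$ with the following property. Let $X$ be an embedded solution of \eqref{eq:flow} which satisfies \eqref{eq:cone}, and let $m=\min_MF(\cdot,0)$. Then for all $x\in M$ and $0<t<T$,
\begin{equation}\label{eq:main}
\max\left\{\overline Z(x,t),-\underline Z(x,t)\right\}\leq C\left(F(x,t)+\frac1{m^5t^3}\right).
\end{equation}
Moreover, if $1/r$ denotes the right-hand side, then $r^2<t$, and for $t-r^2\leq s\leq t$ the set $M_s\cap B_r(X(x,t))$ lies in a single graph over the tangent plane at $(x,t)$ and has $|A|\leq1/r$.
\end{theorem}

The initial hypersurface enters only through $m$ and $\Gamma_0$, so no bound on its sphere curvatures is needed. We record the principal consequence before turning to the proof.

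\begin{corollary}\label{cor:main}
Every embedded solution of \eqref{eq:flow} which satisfies \eqref{eq:cone} is non-collapsing on both sides: for some constant $C'$ depending on the solution,
$$
-C'F\leq\underline Z\leq\overline Z\leq C'F\qquad\text{on }M\times[0,T).
$$
In particular this holds for all embedded solutions in each of the following cases:
\begin{enumerate}[label={\rm(\roman*)}]
\item $n=2$;
\item $F$ is convex and $\Gamma$ contains the positive cone;
\item $F$ is concave and vanishes on $\partial\Gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By the maximum principle $F\geq m$ and $T<\infty$ (see \eqref{eq:room} below). On $[0,T/2]$ the function $Z$ is bounded, because $X$ is a smooth family of embeddings of a compact manifold. For $t\geq T/2$ we have $m^{-5}t^{-3}\leq8(m^2T)^{-3}F$, so \eqref{eq:main} gives the estimate. In each of the cases (i)--(iii) it is known that every compact solution satisfies \eqref{eq:cone}, for a cone determined by the initial data; see \cite[Section 1.1]{LL} and \cite{A94,A10,ALM15}.
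\end{proof}

Case (iii) includes the roots $\sigma_k^{1/k}$ and the quotients $\sigma_k/\sigma_{k-1}$ of elementary symmetric functions on the G\aa rding cones, as well as the flow of two-convex hypersurfaces studied by Brendle and Huisken \cite{BH}.

Our method differs from that of \cite{ALM,AL,SZ1} in that we derive no differential inequality for $Z$. Accordingly we do not claim that $\sup\overline Z/F$ or $\inf\underline Z/F$ is monotone, and we need \eqref{eq:cone}, which the one-sided results of \cite{ALM} do not.

\section{Interlude: The Convex Hull Principle}\label{sec:hull}

Let $\Omega_t$ be the bounded open set enclosed by $M_t$, and let $E_t=\RR^{n+1}\setminus\overline\Omega_t$ be its exterior. Since $F>0$, we have $\overline E_s\subset E_t$ for $s<t$, and the hypersurfaces $M_t$ foliate the region they sweep out.

Condition \eqref{eq:cone} bounds the largest principal curvature by a multiple of the speed. Because of this, a curve in the exterior which moves by a slow curve-shortening flow can never catch up with $M_t$. In this section we use this fact to show that $E_t$ fills out local convex hulls. The idea has several precedents. For convex solutions, curvature inequalities for planar sections are used by X.-J. Wang \cite{XJWang}, by Bourni, Langford and Lynch \cite{BLL}, and in \cite{SZ2}. The connection between convex hulls and motion by an extreme principal curvature is studied in \cite{GMRR}. The flow of polygons used below is a discrete version of the flow of ramps of Altschuler and Grayson \cite{AG}.

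For a bounded convex set $K$ we denote by $\hat K$ the closure of $\{x-y:\ x,y\in K\}$. In the next theorem the speed need not be a function of the curvatures.

\begin{theorem}\label{thm:hull}
Let $M_t$, $0\leq t<T$, be closed embedded hypersurfaces moving smoothly inwards with a speed $F>0$ such that $\kappa_{\max}\leq\Lambda F$. Let $K$ be an open convex set of diameter at most $\rho$, and let $p_0,\dots,p_k$ lie in one component $V$ of $E_t\cap K$. Suppose that $\mu>0$ and that $z+\mu\hat K$ lies in the interior of the convex hull of $\{p_0,\dots,p_k\}$. If
$$
t+9\Lambda k^2\rho^2/\mu\leq t'<T,
$$
then $z$ belongs to the component of $E_{t'}\cap K$ which contains $V$.
\end{theorem}

We first show that families of paths can be straightened in a time which is independent of their lengths.

\begin{lemma}\label{lem:straighten}
Let $M_t$, $K$ and $\rho$ be as in Theorem \ref{thm:hull}. Let $S$ be a compact metric space, let $\gamma:S\times[0,1]\to E_t\cap K$ be continuous, and suppose that $\mu>0$ and $t'=t+9\Lambda\rho^2/\mu<T$. Then there is a continuous map $\tilde\gamma:S\times[0,1]\to E_{t'}\cap K$, equal to $\gamma$ on $S\times\{0,1\}$, such that
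$$
\tilde\gamma(\sigma,s)-(1-s)\gamma(\sigma,0)-s\gamma(\sigma,1)\in\mu\hat K\qquad\text{for all }(\sigma,s).
$$
\end{lemma}

\begin{proof}
Put $t_1=t+8\Lambda\rho^2/\mu$. By embeddedness, compactness and Taylor's theorem there is $\ell>0$ such that, for $\tau\in[t,t_1]$,
\begin{equation}\label{eq:taylor}
\langle y-x,\nu(x)\rangle\geq-\Lambda F(x)|y-x|^2\qquad\text{if }x\in M_\tau,\ y\in\overline E_\tau,\ |y-x|\leq\ell .
\end{equation}
We also take $\ell<\dist(E_{t_1},\Omega_{t'})$. Choose $N$ so large that, for every $\sigma$, the polygon with vertices $x_i(t)=\gamma(\sigma,i/N)$, $0\le i\le N$, has edges $v_i=x_{i+1}-x_i$ of length at most $\ell$. The numbers $\ell$ and $N$ depend on the solution, but they will not enter the final estimate.

Write $(\Delta x)_i=x_{i+1}-2x_i+x_{i-1}$. We keep $x_0$ and $x_N$ fixed and, for $\tau\geq t$, solve
$$
\frac{dx_i}{d\tau}=a_i(\Delta x)_i,\qquad a_i=\frac1{2\Lambda\left(|v_i|^2+|v_{i-1}|^2+\rho^2/N^2\right)},\qquad0<i<N.
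$$
By the discrete maximum principle the vertices stay in the convex hull of their initial positions. The solution therefore exists for all $\tau\geq t$, lies in $K$, and depends continuously on $\sigma$. With $a_0=a_N=0$ we have
$$
\frac{dv_i}{d\tau}=a_{i+1}(v_{i+1}-v_i)+a_i(v_{i-1}-v_i),
$$
so the bound $\max_i|v_i|\leq\ell$ is preserved.

We claim that $x_i(\tau)\in E_\tau$ for all $i$ and all $\tau\in[t,t_1]$. Otherwise consider the first time at which some $x_i$ lies on $M_\tau$. Then $0<i<N$, and differentiating the signed distance to $M_\tau$ gives $\langle dx_i/d\tau,\nu\rangle+F\leq0$. But \eqref{eq:taylor} with $y=x_{i\pm1}$ gives $\langle dx_i/d\tau,\nu\rangle\geq-F/2$. This proves the claim.

Next let
$$
y_i=x_i-\Big(1-\frac iN\Big)x_0-\frac iNx_N\in\hat K,\qquad q_i=|x_i-x_0|^2+\frac{\rho^2i^2}{2N^2}\in[0,2\rho^2].
$$
For $0<i<N$ we have $dy_i/d\tau=a_i(\Delta y)_i$ and $dq_i/d\tau=a_i(\Delta q)_i-\frac1{2\Lambda}$. If $\xi$ is a linear function with $\xi\leq1$ on $\hat K$, it follows that
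$$
\phi_i=\xi(y_i)+\frac\mu{4\rho^2}\,q_i+\frac{\mu(\tau-t)}{8\Lambda\rho^2}
$$
satisfies $d\phi_i/d\tau=a_i(\Delta\phi)_i$. We have $\phi_i\leq1+\mu/2$ when $\tau=t$, and also when $i\in\{0,N\}$ and $\tau\leq t_1$. Hence $\phi_i(t_1)\leq1+\mu/2$ for all $i$, which gives $\xi(y_i(t_1))\leq\mu/2$. Since $\xi$ was arbitrary, $y_i(t_1)\in\mu\hat K$.

Define $\tilde\gamma(\sigma,\cdot)$ to be the piecewise linear path with $\tilde\gamma(\sigma,i/N)=x_i(t_1)$. It lies within distance $\ell$ of $E_{t_1}$, hence in $E_{t'}$. The other assertions follow from the convexity of $K$ and $\hat K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hull}]
Let $S=z+\mu\hat K$. There are continuous functions $\lambda_0,\dots,\lambda_k>0$ on $S$ with $\sum\lambda_i=1$ and $\sum\lambda_i(y)p_i=y$. Indeed, affine functions with these properties exist near each interior point of the convex hull, and they can be combined by a partition of unity. Put
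$$
f_i=\frac{\lambda_0p_0+\dots+\lambda_ip_i}{\lambda_0+\dots+\lambda_i}.
$$
Then $f_0=p_0$, $f_k(y)=y$, and $f_i=(1-s_i)f_{i-1}+s_ip_i$ for continuous functions $s_i:S\to[0,1]$.

Let $t_i=t+9\Lambda ik\rho^2/\mu$, and let $V_i$ be the component of $E_{t_i}\cap K$ containing $V$. We construct continuous maps $\tilde f_i:S\to V_i$ such that $\tilde f_i-f_i$ takes values in $\frac{i\mu}k\hat K$, starting with $\tilde f_0=p_0$. Since $S$ is contractible and $V_{i-1}$ is path connected, there is a homotopy $\gamma$ in $V_{i-1}$ from $\tilde f_{i-1}$ to the constant map $p_i$. Apply Lemma \ref{lem:straighten} to $\gamma$, with $\mu/k$ in place of $\mu$. Then $\tilde f_i(y)=\tilde\gamma(y,s_i(y))$ has the required properties.

The map $y\mapsto z+y-\tilde f_k(y)$ now sends $S$ to itself. By Brouwer's theorem it has a fixed point $y$, and so $z=\tilde f_k(y)\in V_k$.
\end{proof}

\begin{remarks*}
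{\bf (1).} Nothing is assumed about the width of $V$. If the two sides of a thin layer of $\Omega_t$ are joined by a hole, however small, then the layer soon disappears near the hole. Thus Theorem \ref{thm:hull} does the work of the expanding hole and sheeting theorems in \cite{White00}.

{\bf (2).} The condition on $z$ and $\mu$ is affine invariant. We will apply it to very thin boxes $K$, with $\mu$ independent of their thickness.
\end{remarks*}

\section{Proof of the Main Theorem}

The proof has four parts. We first show that a piece of the exterior which almost lies in a half-space is bounded by a graph with controlled curvature (Lemmas \ref{lem:density}--\ref{lem:regularity}). Next, in a blow-up sequence a small flat disc extends to a whole plane at all earlier times (Lemma \ref{lem:spread}). We then exclude thin layers of $\Omega_t$ (Lemma \ref{lem:membrane}). Finally we show that $E_t$ is close to a half-space at all scales below the one in \eqref{eq:main}.

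This outline is modelled on the work of White \cite{White00} and of Haslhofer and Kleiner \cite{HK} on mean curvature flow. In particular, the use of the Harnack inequality for the distance between two sheets is due to White. Those arguments rely on the monotonicity formula, and \cite{HK} takes two-sided non-collapsing as a hypothesis. We use instead Theorem \ref{thm:hull} and Savin's method of improvement of flatness \cite{Savin} (see \cite{YWang,DGS} for parabolic versions).

We begin with some consequences of the hypotheses. If $\kappa\in\Gamma$, then averaging over permutations shows that $\frac Hn(1,\dots,1)\in\Gamma$, and Euler's relation at this point gives $H>0$. We may therefore enlarge $\Gamma_0$ so that it is symmetric and convex. The set $\mathcal C$ of symmetric matrices with eigenvalues in $\Gamma_0$ is then convex \cite{Davis}. By compactness there is $\Lambda\geq1$ such that on $\mathcal C\setminus\{0\}$
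\begin{equation}\label{eq:Lambda}
\Lambda^{-1}I\leq\dot F\leq\Lambda I,\qquad|A|\leq\Lambda F,\qquad\Lambda^{-1}H\leq F\leq\Lambda H,
\end{equation}
where $\dot F$ is the derivative of $F$ as a function of $A$. From now on $c$ and $C$ denote positive constants which depend only on $n$, $F$ and $\Gamma_0$, unless a further dependence is indicated. We write $x=(x',x_{n+1})$, and use $B_r$ and $B'_r$ for open balls in $\RR^{n+1}$ and $\RR^n$.

With $\mathcal L=\dot F^{kl}\nabla_k\nabla_l$ we have the standard equations \cite{A94}
\begin{equation}\label{eq:evol}
(\partial_t-\mathcal L)X=0,\qquad(\partial_t-\mathcal L)F=\dot F^{kl}(A^2)_{kl}F\geq cF^3.
\end{equation}
These give
\begin{equation}\label{eq:room}
F\geq m,\qquad m^2T\leq C,\qquad\dist(M_0,M_t)\geq mt.
\end{equation}
The first two follow from the maximum principle, and the third holds because the arrival time has gradient of length $1/F$. Thus if $p\in M_t$ and $r\leq\eps mt$ with $\eps\leq1$, then $B_r(p)\subset\Omega_0$ and $r^2\leq C\eps^2t$. Both $mt$ and $m^5t^3$ scale as lengths under parabolic dilation, and $m^5t^3\leq Cmt$. When we translate the time variable, $t$ in these expressions still means the time elapsed since the start of the flow.

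Suppose that part of $M_t$ is a graph $x_{n+1}=w(x',t)$, with $\nu$ pointing upwards. Let $g=I+Dw\otimes Dw$ and $W=\sqrt{1+|Dw|^2}$. Then $w_t=-WF$ and $g^{ij}w_{ij}=-WH$, so
\begin{equation}\label{eq:graph}
\Lambda g^{ij}w_{ij}\leq w_t\leq\Lambda^{-1}g^{ij}w_{ij}<0.
\end{equation}
Where $Dw$ is bounded, the quantities $F$, $|w_t|$ and $|D^2w|$ are comparable. By \eqref{eq:evol} and the chain rule, $F$ satisfies, as a function of $(x',t)$,
\begin{equation}\label{eq:Fgraph}
F_t=a^{ij}F_{ij}+bF,\qquad a^{ij}=\dot F(\nabla X_i,\nabla X_j),\qquad0\leq b\leq CF^2,
\end{equation}
where $X_i$ are the coordinates of $X$. This equation is uniformly parabolic where $Dw$ is bounded.

We also need to extend $F$ to all symmetric matrices. Let $\mathcal P(B)$ be the maximum of $\tr(aB)$ over $\Lambda^{-1}I\leq a\leq\Lambda I$, and set $F(0)=0$. Since $\mathcal C$ is convex, $F(B)\leq F(A)+\mathcal P(B-A)$ for $A,B\in\mathcal C$. Hence $\tilde F(B)=\inf_{A\in\mathcal C}\{F(A)+\mathcal P(B-A)\}$ agrees with $F$ on $\mathcal C$, is homogeneous of degree one, and satisfies $\tilde F(B)-\tilde F(B')\leq\mathcal P(B-B')$. So $G(B)=-\tilde F(-B)$ is uniformly elliptic, and graphs as above satisfy
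\begin{equation}\label{eq:G}
w_t=G\big(g^{-1/2}D^2w\,g^{-1/2}\big).
\end{equation}

We will use the following estimates, none of which requires concavity. Here $Q_r=B'_r\times(-r^2,0]$.
\begin{itemize}
\item The Krylov--Safonov estimates (\cite{KS}; see \cite[Chapter VII]{Lieberman}). Let $f\geq0$, with $f_t$ and $D^2f$ locally bounded, solve $f_t=a^{ij}f_{ij}+bf$ almost everywhere in $Q_2$. Then
\begin{equation}\label{eq:KS}
\|f\|_{C^\alpha(Q_1)}\leq C\|f\|_{L^1(Q_2)},\qquad\sup_{B'_1\times[-3,-2]}f\leq C\inf_{Q_1}f,
\end{equation}
where $\alpha>0$ and $C$ depend only on $n$, the ellipticity constants and $\sup|b|$. By chaining the second inequality, a non-negative solution on $B'_R\times(s_0,s]$ is bounded on each compact subset of $B'_R\times(s_0,s)$ by a multiple of $f(0,s)$.
\item The $C^{1,\alpha}$ estimate \cite{LWang}. If $v$ is a bounded continuous viscosity solution of $v_t=G(D^2v)$ in $Q_1$, then there is $\omega\in\RR^n$ such that
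\begin{equation}\label{eq:C1a}
|\omega|\leq C\sup|v|,\qquad|v(x',0)-v(0,0)-\omega\cdot x'|\leq C|x'|^{1+\alpha}\sup|v|,
\end{equation}
where $\alpha>0$ and $C$ depend only on $n$ and $\Lambda$.
\end{itemize}

The first lemma is a standard consequence of the one-sided minimizing property of mean convex foliations (compare \cite{White00,HK}).

\begin{lemma}\label{lem:density}
If $q\in E_t$ and $B_\rho(q)\subset\Omega_0$, then the component $V$ of $E_t\cap B_\rho(q)$ which contains $q$ has volume at least $c(n)\rho^{n+1}$.
\end{lemma}

\begin{proof}
The normals of the foliation define a unit vector field $\nu$ on $\Omega_0\setminus\Omega_t$ with divergence $H>0$. Let $v(s)>0$ be the volume of $V\cap B_s(q)$. For almost every $s<\rho$, the divergence theorem shows that the part of the boundary of this set which lies in $M_t$ has area at most $v'(s)$. The isoperimetric inequality then gives $c\,v^{n/(n+1)}\leq2v'$, and the result follows by integration.
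\end{proof}

If $U$ is a union of components of the intersection of $E_t$ with an open set $\mathcal O$, we write $U_s=U\cap E_s$ for $s\leq t$. This is a union of components of $E_s\cap\mathcal O$, and it increases with $s$. Near a point of $\partial U_{s_0}\cap\mathcal O$, the sets $U_s$ and $E_s$ coincide for all $s\le t$ close to $s_0$.

Suppose that $\psi(x',s)$ is smooth and that $x_{n+1}-\psi(x',s)$, restricted to $x\in\overline U_s$ and $s\leq s_0$, has a local minimum at a point of $\mathcal O$ at time $s_0$. That point lies on $M_{s_0}$, and near it the flow is a graph $w$ with upward normal. At the point we have $Dw=D\psi$, $D^2w\geq D^2\psi$ and $w_s\leq\psi_s$. By \eqref{eq:graph},
\begin{equation}\label{eq:contact}
g^{ij}\psi_{ij}<0\qquad\text{and}\qquad\psi_s\geq\Lambda g^{ij}\psi_{ij}.
\end{equation}
The first inequality needs only a spatial minimum. Note that $\frac12I\leq g^{-1}\leq I$ if $|D\psi|\leq1$.

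\begin{definition}
Let $h>0$ and let $e$ be a unit vector. A set $U$ is \emph{$h$-flat in $B_r(p)$ at time $t$, in the direction $e$,} if it is a union of components of $E_t\cap B_r(p)$, $p\in\partial U$, and $\langle x-p,e\rangle>-h$ for all $x\in U$.
\end{definition}

This is a one-sided condition at a single time. The following Harnack inequality turns it into a two-sided condition at earlier times.

\begin{lemma}\label{lem:harnack}
There is $c_0\in(0,\frac14)$, and for each $\tau\geq1$ a constant $C_\tau\geq1$, such that the following holds. If $U$ is $h$-flat in $B_r(p)$ at time $t$ in the direction $e$, and $C_\tau r\leq mt$, then
$$
B_{c_0r}(p)\cap\{x:\ \langle x-p,e\rangle>C_\tau h\}\subset U_{t-\tau r^2}.
$$
\end{lemma}

\begin{proof}
Normalize so that $r=1$, $t=0$, $e=e_{n+1}$ and $p=(0,h)$. Then $x_{n+1}>0$ on $U$. Set
$$
a=\frac1{32\sqrt n},\qquad\Theta=\tau+\frac{72\Lambda(4n)^2}a,\qquad N=\frac{2\Lambda(n+1)^2}{a^2},\qquad\beta=2\E^{N\Theta}h.
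$$
If $C_\tau$ is large, then by \eqref{eq:room} the flow is defined on $[-\Theta,0]$ and Lemma \ref{lem:density} applies to balls contained in $B_1(p)$. The assertion is empty unless $C_\tau h<c_0$, so we may assume that $\beta$ is as small as we wish.

\emph{Step 1: There is $q\in U_{-\Theta}$ with $|q'|<a$ and $q_{n+1}<\beta$.}
For $|x'|\leq a$ and $-\Theta\leq s\leq0$ let $\zeta=1-|x'|^2/a^2$ and $\psi=\beta\E^{-N(s+\Theta)}\zeta^2$. Then $|D\psi|\leq1$, and whenever $\frac12I\le g^{-1}\le I$,
$$
a^2g^{ij}(\zeta^2)_{ij}\geq4(1-\zeta)-4n\zeta\geq-(n+1)^2\zeta^2.
$$
Thus $\psi_s<\Lambda g^{ij}\psi_{ij}$ where $\zeta>0$. Minimize $x_{n+1}-\psi$ over the compact set where $-\Theta\leq s\leq0$, $x\in\overline U_s$, $|x'|\leq a$ and $x_{n+1}\leq\frac14$. The value at $(p,0)$ is $-h$, so at the minimum $0\leq x_{n+1}<\psi\leq\beta$ and $|x'|<a$. By \eqref{eq:contact} the minimum occurs at $s=-\Theta$. A nearby point of $U_{-\Theta}$ serves as $q$.

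Now fix $\lambda\in[C\beta,c]$, where $C$ is large and $c$ is small, depending only on $n$. Let $K=B'_{1/2}\times(-\lambda,\lambda)\subset B_1(p)$, and let $V\subset U$ be the component of $E_{-\Theta}\cap K$ containing $q$. Let $y\in\RR^n$ with $|y|=\frac18$.

\emph{Step 2: There is $q_y\in V$ with $|q_y'-y|<a$ and height less than $\lambda/8$.}
Suppose not. On the annulus $a/2\leq\varrho\leq\frac14$, where $\varrho=|x'-y|$, let
$$
\psi=\frac\lambda8\Big(\frac a2\Big)^{2n}\left(\varrho^{-2n}-4^{2n}\right).
$$
Then $0\leq\psi<\lambda/8$ and $|D\psi|\leq1$. With $g=I+D\psi\otimes D\psi$ we have
$$
g^{ij}\psi_{ij}\geq\tfrac12\psi_{\varrho\varrho}+(n-1)\psi_\varrho/\varrho>0.
$$
Since $\frac1{16}\leq|q'-y|\leq\frac3{16}$ and $\lambda\geq C\beta$, we have $\psi(q')>\beta$. So $x_{n+1}-\psi$ has a negative minimum on the part of $\overline V$ over the annulus. This is not attained over the outer boundary, where $\psi=0$, or on the top of $K$. By our supposition it is not attained over the inner boundary either. This contradicts the first inequality in \eqref{eq:contact}.

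\emph{Step 3: There is $\bar q_y\in V$ with $|\bar q_y'-y|<2a$ and height $7\lambda/8$.}
The component of $E_{-\Theta}\cap B_a(q_y)$ containing $q_y$ lies in $U$, and by Lemma \ref{lem:density} its volume is at least $c(n)a^{n+1}$. As $\lambda$ is small, it is not contained in the slab $0<x_{n+1}<\lambda$. We can therefore follow a path in it from $q_y$ until the height first equals $7\lambda/8$. This path stays in $K$, and so its endpoint lies in $V$.

\emph{Step 4.}
Let $y$ run through the points $\pm\frac18e_i$, $1\leq i\leq n$, whose convex hull contains $B'_{4a}$. The convex hulls of the points $q_y'$ and of the points $\bar q_y'$ both contain $B'_{2a}$. Hence the convex hull of the $4n$ points $q_y,\bar q_y$ contains $B'_{2a}\times[\lambda/8,7\lambda/8]$. Since $\hat K=\overline{B'_1}\times[-2\lambda,2\lambda]$, Theorem \ref{thm:hull} applies with $\rho=2$ and $\mu=a/2$ to each point $z\in B'_a\times\{\lambda/2\}$. By the choice of $\Theta$ it gives $z\in U_{-\tau}$. Letting $\lambda$ vary we obtain $B'_a\times[C\beta/2,c/2]\subset U_{-\tau}$, which proves the lemma.
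\end{proof}

\begin{lemma}\label{lem:improve}
There are $\theta,\delta_0\in(0,1)$ such that the following holds. Let $U$ be $h$-flat in $B_r(p)$ at time $t$ in the direction $e$, with $h\leq\delta_0r$ and $r\leq\delta_0mt$. Then $U\cap B_{\theta r}(p)$ is $\frac12\theta h$-flat in $B_{\theta r}(p)$ in a direction $e'$ with $|e'-e|\leq Ch/r$.
\end{lemma}

\begin{proof}
Consider a sequence of flows and sets $U^j$ which satisfy the hypotheses with $\delta_0\to0$. Normalize so that $r=1$, $p=0$, $t=0$ and $e=e_{n+1}$; then $h_j\to0$. It suffices to prove the conclusion along a subsequence, with $\theta$ and $C$ independent of the sequence.

Let $\mathcal Z=\overline{B'_{c_0/2}}\times[-c_0/2,c_0/2]$ and $\Sigma^j_s=\partial U^j_s\cap\mathcal Z$. By Lemma \ref{lem:harnack}, for $-1\leq s\leq0$ the set $U^j_s$ contains the points of $\mathcal Z$ above height $C_1h_j$, and it contains none below height $-h_j$. So $\Sigma^j_s$ lies in the slab $|x_{n+1}|\leq C_1h_j$ and meets every vertical segment which crosses $\mathcal Z$.

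Fix $|y|\leq c_0/4$ and $\sigma\in[-\frac12,0]$. For $\rho\leq c_0/4$ let $a_-(\rho)$ and $a_+(\rho)$ be the least and greatest values of $x_{n+1}$ for
$$
x\in\Sigma^j_s,\qquad|x'-y|\leq\rho,\qquad\sigma-\rho^2\leq s\leq\sigma,
$$
and let $\operatorname{osc}(\rho)=a_+(\rho)-a_-(\rho)$. Put $\eta=c_0/8$. Since $U_s^j$ increases with $s$, the value $a_-(\eta\rho)$ is attained at a point $q\in\Sigma^j_\sigma$. The set $U^j_\sigma\cap B_{\rho/2}(q)$ is $h$-flat for every $h>a_-(\eta\rho)-a_-(\rho)$. If $\rho>8C_1h_j/c_0$, then the points which define $a_+(\eta\rho)$ all lie in $B_{c_0\rho/2}(q)$, and none of them lies in $E^j_{\sigma-\rho^2/4}$. Lemma \ref{lem:harnack} therefore gives
$$
\operatorname{osc}(\eta\rho)\leq C_1\big(a_-(\eta\rho)-a_-(\rho)\big)\leq C_1\big(\operatorname{osc}(\rho)-\operatorname{osc}(\eta\rho)\big).
$$
By iteration, $\operatorname{osc}(\rho)\leq Ch_j(\rho+h_j)^\gamma$ for some $\gamma>0$. Hence along a subsequence the sets $\{(x',s,x_{n+1}/h_j):\ x\in\Sigma^j_s\}$, restricted to $\overline{B'_{c_0/4}}\times[-\frac12,0]$, converge in the Hausdorff distance to the graph of a continuous function $v(x',s)$. It satisfies $|v|\leq C_1$ and $v(0,0)=0$.

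We claim that $v_s=G(D^2v)$ in the viscosity sense. Let $\phi$ be smooth, and let $v-\phi$ have a strict local minimum at an interior point. Then $x_{n+1}-h_j\phi(x',s)$, restricted to $x\in\Sigma^j_s$, has minima over a fixed neighbourhood in $(x',s)$ which converge to that point. At such a minimum the flow is locally a graph. No point of $\Sigma^j_s$ lies vertically below it, so $\nu$ points upwards. By \eqref{eq:G} and the monotonicity and homogeneity of $G$,
$$
\phi_s\geq G\big(g_j^{-1/2}D^2\phi\,g_j^{-1/2}\big),\qquad g_j=I+h_j^2D\phi\otimes D\phi .
$$
In the limit $\phi_s\geq G(D^2\phi)$. At a maximum no point of $\Sigma^j_s$ lies vertically above, so $\nu$ again points upwards and we get the opposite inequality. This proves the claim.

By \eqref{eq:C1a} there are $\theta\in(0,c_0/4)$, independent of the sequence, and $\omega\in\RR^n$ with $|\omega|\leq C$, such that $v(x',0)\geq\omega\cdot x'-\theta/4$ for $|x'|\leq\theta$. For large $j$ it follows that $x_{n+1}>h_j(\omega\cdot x'-\theta/2)$ on $U^j\cap B_\theta$. This is the conclusion, with $e'$ the unit vector in the direction of $(-h_j\omega,1)$.
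\end{proof}

\begin{lemma}\label{lem:regularity}
There is $c_1\in(0,1)$, and for each $\tau\geq1$ there are $\delta_\tau\in(0,1)$ and $C(\tau)$, such that the following holds. Let $U$ be $h$-flat in $B_r(0)$ at time $t$ in the direction $e_{n+1}$, with $h\leq\delta_\tau r$ and $r\leq\delta_\tau mt$. Then there is a smooth function $w$ on $B'_{c_1r}\times[t-\tau r^2,t]$, with $|w|<c_1r$, such that
$$
U_s=\{x_{n+1}>w(x',s)\}\qquad\text{within }B'_{c_1r}\times(-c_1r,c_1r),
$$
and
\begin{equation}\label{eq:regularity}
|w|+r|Dw|+r^2|D^2w|+r^2|w_s|\leq C(\tau)h.
\end{equation}
\end{lemma}

\begin{proof}
Take $r=1$ and $t=0$, and define $\mathcal Z$ and $\Sigma_s$ as in the previous proof. Let $-\tau-1\leq s\leq0$. By Lemma \ref{lem:harnack}, $\Sigma_s$ lies in the slab $|x_{n+1}|\leq C(\tau)h$ and meets every vertical segment which crosses $\mathcal Z$. So for each $q\in\Sigma_s$ the set $U_s\cap B_{1/2}(q)$ is $C(\tau)h$-flat. If $\delta_\tau$ is small we may apply Lemma \ref{lem:improve} repeatedly. We find that $U_s\cap B_{\theta^k/2}(q)$ is $C(\tau)(\theta/2)^kh$-flat in a direction $e^{(k)}$, where $e^{(0)}=e_{n+1}$ and $|e^{(k+1)}-e^{(k)}|\leq C(\tau)2^{-k}h$. Since $M_s$ is smooth at $q$, the limit of $e^{(k)}$ must be $\nu(q)$.

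Thus $|\nu-e_{n+1}|\leq C(\tau)h$ on $\Sigma_s$. An upward vertical segment therefore enters $U_s$ transversally at each point where it meets $\Sigma_s$, and so it meets $\Sigma_s$ exactly once. Hence $\Sigma_s$ is the graph of a smooth function $w(\cdot,s)$ with $|w|+|Dw|\leq C(\tau)h$.

It remains to estimate $F$. Let $\rho=c_0/2$ and $\sigma\in[-\tau,0]$. On $\overline{B'_\rho}\times[\sigma-\rho^2,\sigma]$ put $d=\rho-\max\{|x'|,\sqrt{\sigma-s}\}$. We claim that $dF\leq2$. If not, let $(y,s_0)$ be a maximum point of $dF$, and let $F_0$ be the value of $F$ there. Then $F\leq2F_0$ on $B'_{1/F_0}(y)\times[s_0-F_0^{-2},s_0]$. After dilation by $F_0$, equation \eqref{eq:Fgraph} has bounded coefficients on this cylinder. The H\"older estimate in \eqref{eq:KS} then gives $F\geq F_0/2$ on $B'_{c/F_0}(y)\times\{s_0\}$. Integrating
$$
-\operatorname{div}(Dw/W)=H\geq F_0/(2\Lambda)
$$
over this ball, we get $\sup|Dw|\geq c$. This is false if $\delta_\tau$ is small, and the claim follows.

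So \eqref{eq:Fgraph} has bounded coefficients on $Q=B'_{\rho/2}\times(\sigma-\rho^2/4,\sigma]$. By \eqref{eq:KS} again,
$$
\sup_{B'_{\rho/4}}F(\cdot,\sigma)\leq C\int_QF\leq C\int_Q(-w_s)\leq C(\tau)h.
$$
This proves \eqref{eq:regularity} with $c_1=\rho/4$.
\end{proof}

By a \emph{blow-up sequence} we mean a sequence of solutions with the same $F$ and $\Gamma_0$, together with times $t_j$ and radii $r_j$ such that $r_j/(m_jt_j)\to0$. We always rescale and translate time so that $r_j=1$ and $t_j=0$. For such a sequence the conditions involving $mt$ in the preceding lemmas hold at any fixed radius and any fixed time $t\leq0$, once $j$ is large.

A \emph{flat sheet} over an open set $O\subset\RR^n$ at time $t$ is a sequence of smooth functions $w_j$, defined on any given compact subset of $O$ for large $j$, such that $w_j\to0$ locally uniformly and the graph of $w_j$ lies in $M^j_t$ with $\nu$ pointing upwards.

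\begin{lemma}\label{lem:spread}
Suppose that a blow-up sequence has a flat sheet $w_j$ over a ball $B'_R$ at time $0$. Then on each compact subset of $(B'_R\times\{0\})\cup(\RR^n\times(-\infty,0))$, and for large $j$, the functions $w_j$ extend smoothly so that the graph of $w_j(\cdot,s)$ lies in $M^j_s$ with upward normal. Moreover $w_j$, $Dw_j$, $D^2w_j$ and $\partial_sw_j$ tend to zero locally uniformly.
\end{lemma}

\begin{proof}
Suppose that $w_j$ is a flat sheet over $B'_{2\rho}(y)$ at a time $t\leq0$. The part of $E^j_t\cap B_\rho((y,w_j(y)))$ above the graph is $h_j$-flat, with $h_j\to0$. Apply Lemma \ref{lem:regularity} with $\tau$ arbitrary. It shows that $w_j$ extends over $B'_{c_1\rho}(y)$ to any bounded interval of times $s\leq t$, with the stated convergence, and that for large $j$
\begin{equation}\label{eq:above}
R^j_s:=\{x:\ |x'-y|<c_1\rho,\ w_j(x',s)<x_{n+1}<c_1\rho/2\}\subset E^j_s.
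\end{equation}
Two such extensions agree on their common domain for large $j$, because by \eqref{eq:above} neither graph can pass above the other. So local sheets can be patched together. Let $O_t$ be the union of the balls over which there is a flat sheet at time $t$. We have shown that $O_t\subset O_s$ for $s\leq t$, and it remains to prove that $O_s=\RR^n$ for all $s<0$.

We claim that there is a constant $\tau_0>1$ such that
\begin{equation}\label{eq:spread}
B'_{2\rho}(y)\subset O_t\quad\Longrightarrow\quad B'_{3\rho}(y)\subset O_{t-\tau_0\rho^2}.
\end{equation}
We may take $\rho=1$, $y=0$ and $t=0$. Let $L=4/c_1$, $s=1-\tau_0$ and $p_j=(0,w_j(0,s))$. Let $V^j$ be the component of $E^j_s\cap B_L(p_j)$ which contains $R^j_s$.

Suppose that, for infinitely many $j$, $V^j$ is not $\delta_1L$-flat in the direction $e_{n+1}$. Along a subsequence $V^j$ then contains points which converge to some $q\in\overline B_L$ with $q_{n+1}\leq-\delta_1L$. By \eqref{eq:above} it also contains points which converge to $\frac{c_1}4e_{n+1}$ and to $\pm\frac{c_1}4e_i$, $1\leq i\leq n$. The origin is interior to the convex hull of these $2n+2$ limit points. Since $q$ ranges over a compact set, this hull contains a ball $B_{3\eta}$ with $\eta>0$ depending only on $n$, $c_1$ and $\delta_1$. Apply Theorem \ref{thm:hull} with $K=B_L(p_j)$ and $\mu=\eta/(2L)$. If we choose
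$$
\tau_0=1+9\Lambda(2n+1)^2(2L)^3/\eta,
$$
it gives $B_\eta\subset E^j_0$ for large $j$ in the subsequence. This is impossible, since the points $(0,w_j(0,0))\in M^j_0$ tend to the origin.

Hence for large $j$ Lemma \ref{lem:regularity} applies to $V^j$, with $\tau=1$ and $r=L$. It provides graphs $\tilde w_j$ over $B'_4\times[s-L^2,s]$ with uniformly bounded gradient and curvature. These agree with $w_j$ over $B'_{c_1}$ at times $\sigma\in[s-1,s]$, because $R^j_\sigma\subset V^j\cap E^j_\sigma$. In particular $F\to0$ at $(0,s)$. By the Harnack inequality for \eqref{eq:Fgraph}, $F\to0$ uniformly on $B'_3\times\{s-1\}$, and so $D^2\tilde w_j\to0$ there. Since $\tilde w_j$ and $D\tilde w_j$ tend to zero at $(0,s-1)$, the functions $\tilde w_j(\cdot,s-1)$ form a flat sheet over $B'_3$. This proves \eqref{eq:spread}.

By \eqref{eq:spread}, a ball in $O_t$ of radius at least $2\rho$ can be enlarged by $\rho$ at the cost of going back a time $\tau_0\rho^2$. Given $R'>0$, do this $k$ times with $\rho=R'/k$, where $k$ is large. We obtain $B'_{R+R'}\subset O_s$ for $s=-\tau_0R'^2/k$. Letting $k\to\infty$ and then $R'\to\infty$ completes the proof.
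\end{proof}

We say that $M_t$ contains a \emph{membrane} of radius $r$ and width $h$ if, in some Euclidean coordinates, it contains the graphs of two smooth functions $w^-<w^+$ on $B'_r$ with $|w^\pm|\leq h$, such that $\nu$ points upwards on the upper graph and downwards on the lower one.

\begin{lemma}\label{lem:membrane}
There is $\eps>0$ such that every membrane in $M_t$ of radius $r$ and width $\eps r$ has $r\geq c\,m^5t^3$.
\end{lemma}

\begin{proof}
We first show that the following holds when $\eps$ is small.
\begin{quote}
$(*)$ If $M_t$ contains a membrane of radius $r\leq\eps mt$ and width $h\leq\eps r$, then $M_{t-r^2}$ contains a membrane of radius $4r$ and width $2h$.
\end{quote}
Otherwise there is a blow-up sequence with membranes $w_j^\pm$ at time $0$, of radius $1$ and width $h_j\to0$, for which the conclusion fails. By Lemma \ref{lem:spread} and its reflection, both $w^+_j$ and $w^-_j$ extend to compact subsets of $\RR^n\times(-\infty,0)$. The two graphs cannot meet, because their normals point to opposite sides and $M_s^j$ is embedded. So the inequality $w^-_j<w^+_j$ persists.

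Apply Lemma \ref{lem:regularity} to the parts of the exterior above $w_j^+$ and below $w_j^-$, which are $2h_j$-flat in the unit balls about $(0,w_j^\pm(0,0))$. On each of the two graphs it gives
\begin{equation}\label{eq:axis}
|w_j^\pm|+|Dw_j^\pm|+F\leq Ch_j\qquad\text{at }x'=0,\ -1\leq s\leq0.
\end{equation}
The coefficients of \eqref{eq:Fgraph} are locally bounded, uniformly in $j$. By the Harnack inequality, $F/h_j$ is therefore locally bounded on $\RR^n\times(-\infty,0)$, uniformly in $j$. The same is then true of $v_j^\pm=w_j^\pm/h_j$, of their time derivatives and of their first two space derivatives. Along a subsequence $v_j^\pm\to v^\pm$ locally uniformly, and these derivatives converge weakly. Since $Dw_j^\pm\to0$, it follows from \eqref{eq:graph} and \eqref{eq:Lambda} that each of the functions $v=v^+$ and $v=-v^-$ satisfies
$$
\Lambda\Delta v\leq v_s\leq\Lambda^{-1}\Delta v\leq0,\qquad|D^2v|\leq-Cv_s
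$$
almost everywhere.

The function $u=v^+-v^-$ is thus non-negative and non-increasing in time, and it solves $u_s=a\Delta u$ for a measurable coefficient $a\in[\Lambda^{-1},\Lambda]$. Let $\bar u=u-\inf u$. For any two points $(x',s)$ and $(y,\sigma)$ and all large $R$, monotonicity and \eqref{eq:KS} give
$$
\bar u(x',s)\leq\bar u(x',\sigma-2R^2)\leq C\bar u(y,\sigma).
$$
Taking the infimum over $(y,\sigma)$ shows that $u$ is constant. Since $v^+$ and $-v^-$ are both non-increasing, they are independent of time, and hence $D^2v^\pm=0$. So $v^\pm=\omega\cdot x'+c^\pm$, with the same vector $\omega$ for both signs. By \eqref{eq:axis} we have $|v_j^\pm(0,s)|\leq1+C|s|$ for $-1\le s\le 0$, and so $|c^\pm|\leq1$.

For large $j$, the graphs of $w_j^\pm(\cdot,-1)$ over $B'_5$ therefore lie within distance $2h_j$ of the plane $x_{n+1}=h_j\omega\cdot x'$. Their slopes, and the slope of this plane, tend to zero. So they contain a membrane of radius $4$ and width $2h_j$ over that plane. This contradiction proves $(*)$.

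We decrease $\eps$ so that $4\eps\leq\delta_1$ and, using \eqref{eq:room}, so that $(2\eps mt)^2\leq t/2$ always holds. Suppose that $M_t$ contains a membrane of radius $r$ and width $\eps r$. If $r>\eps mt/2$ we are done, because $mt\geq c\,m^5t^3$. Otherwise put
$$
r_k=4^kr,\qquad h_k=2^k\eps r,\qquad t_k=t-\sum_{i<k}r_i^2\geq t-r_k^2,
$$
and let $k$ be the first index with $r_k>\eps mt/2$. Then $r_k\leq2\eps mt$ and $t_k\geq t/2$. We can apply $(*)$ $k$ times, and find a membrane of radius $r_k$ and width $h_k$ in $M_{t_k}$. At the centre of its upper graph, Lemma \ref{lem:regularity} gives
$$
m\leq F\leq Ch_k/r_k^2=C\eps\,r^{1/2}r_k^{-3/2}.
$$
Hence $r\geq c\,m^2r_k^3\geq c\,m^5t^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\delta=\delta_1$ be the constant of Lemma \ref{lem:regularity}. For $t>0$ and $p\in M_t$, let $r_*(p,t)$ be the largest $r\leq\delta mt$ such that the whole of $E_t\cap B_r(p)$ is $\delta r$-flat in the direction $\nu(p)$. All small $r$ have this property, and it passes to increasing limits, so $r_*$ is well defined and positive. We claim that
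\begin{equation}\label{eq:claim}
r_*(p,t)\left(F(p,t)+m^{-5}t^{-3}\right)\geq c.
\end{equation}

If this fails, choose solutions and points $(p_j,t_j)$ along which the left-hand side tends to zero. With $r_j=r_*(p_j,t_j)$ these form a blow-up sequence, since $m^5t^3\leq Cmt$. We arrange that $p_j=0$ and $\nu(p_j)=e_{n+1}$. After rescaling, $F(0,0)\to0$, and the quantity $m^5t^3$ tends to infinity at each fixed time.

By Lemma \ref{lem:regularity} the flows are graphs $w_j$ over $B'_{c_1}\times[-1,0]$ near the origin, with bounded gradient and curvature. The Harnack inequality shows that $F\to0$ locally uniformly on $B'_{c_1}\times(-1,0)$. The H\"older estimate in \eqref{eq:KS} extends this to time $0$. Since $w_j$ and $Dw_j$ vanish at $(0,0)$, the functions $w_j(\cdot,0)$ form a flat sheet over $B'_{c_1}$. By Lemma \ref{lem:spread} we obtain a flat sheet $w_j$ over all of $\RR^n$ at the time $s_0=-\delta^2/(2n\Lambda)$.

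We show next that, for large $j$,
\begin{equation}\label{eq:below}
\{x:\ |x'|\leq3,\ -3\leq x_{n+1}<w_j(x',s_0)\}\subset\Omega^j_{s_0}.
\end{equation}
The points just below the graph lie in $\Omega^j_{s_0}$. So if \eqref{eq:below} fails along a subsequence, the set on the left contains a point $q_j\in M^j_{s_0}$. Fix $L\geq4/\delta$. For large $j$, the part of $E^j_{s_0}\cap B_L(q_j)$ below the graph of $w_j$ is $4$-flat in the direction $-e_{n+1}$. By Lemma \ref{lem:regularity} its boundary contains a graph $w_j^-$ over $B'_{c_1L}(q_j')$, with downward normal and with $|w_j^-|\leq C$, where $C$ does not depend on $L$. We have $w_j^-\le w_j$ by construction, and the directions of the normals exclude equality. The two graphs therefore form a membrane of radius $c_1L$ and width $C$. Take $L$ so large that $C\leq\eps c_1L$. Then Lemma \ref{lem:membrane} bounds $m^5t^3$ at time $s_0$ independently of $j$, which is a contradiction. This proves \eqref{eq:below}.

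Now let $z\in B_2$ with $z_{n+1}\leq-2\delta$. By \eqref{eq:below}, $\overline B_\delta(z)\subset\Omega^j_{s_0}$ for large $j$, uniformly in $z$. By \eqref{eq:evol} we have $(\partial_t-\mathcal L)|X-z|^2\geq-2n\Lambda$, so $\dist(z,M^j_s)^2+2n\Lambda s$ is non-decreasing in $s$. The choice of $s_0$ then gives $z\in\Omega^j_0$. Thus $E^j_0\cap B_2$ is $2\delta$-flat in the direction $e_{n+1}$ for large $j$. This contradicts the maximality of $r_*=1$, and proves \eqref{eq:claim}.

Finally, fix $(x,t)$, let $r_*=r_*(X(x,t),t)$, and choose coordinates with $X(x,t)=0$ and $\nu(x,t)=e_{n+1}$. Apply Lemma \ref{lem:regularity} to $U=E_t\cap B_{r_*}$. For $t-r_*^2\leq s\leq t$, the whole intersection of $M_s$ with the cylinder $B'_{c_1r_*}\times(-c_1r_*,c_1r_*)$ is a graph $w$ with $|Dw|\leq C$ and $|D^2w|\leq C/r_*$. Both $w$ and $Dw$ vanish at $(0,t)$. If $X(y,t)$ lies in the cylinder, Taylor's theorem gives $|Z(x,y,t)|\leq C/r_*$. If it does not, then $|Z(x,y,t)|\leq2/|X(y,t)|\leq2/(c_1r_*)$. Together with \eqref{eq:claim}, this proves both assertions of the theorem.
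\end{proof}

\section{Conclusions and remarks}

We close with some consequences of Theorem \ref{thm:main} and a comment on its hypotheses.
\begin{enumerate}[label={(\arabic*).}]
\item Under rescaling about points where $F\to\infty$, the last term in \eqref{eq:main} tends to zero. Every smooth limit flow therefore satisfies $|Z|\leq CF$ with $C=C(n,F,\Gamma_0)$. In particular no such limit is the product of a grim reaper with $\RR^{n-1}$. This was shown for concave speeds in \cite{ALM}, where it was remarked that the exterior estimate for convex speeds does not seem to suffice.

\item Suppose in addition that $F$ is concave, that $F$ is convex, or that $n=2$. Then
$$
|\nabla^kA|\leq C(k,n,F,\Gamma_0)\,F^{k+1}\qquad\text{wherever }F\geq m^{-5}t^{-3}.
$$
To see this, rescale so that $F=1$ at the point in question. The flow is then a graph with bounded gradient and curvature on a backward cylinder of fixed size. By \eqref{eq:KS} we have $F\geq\frac12$ on a smaller such cylinder, so the curvatures there lie in a fixed compact subset of $\Gamma$. The interior $C^{2,\alpha}$ estimates of Krylov \cite{Krylov}, or of Andrews \cite{A04} if $n=2$, and the Schauder estimates now give the bound. Estimates of this form were proved for mean curvature flow in \cite{HK}, and for the two-convex flow in \cite{BH}.

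\item The convexity of $\Gamma$ and the positivity of $F$, which are also assumed in the non-collapsing corollary of \cite{ALM}, force $H>0$. Some condition of this kind is necessary. It is observed in \cite[Section 2]{ALM} that surfaces moving with speed $H+|A|$ on the non-convex cone $\{\kappa_{\max}>0\}$ can lose embeddedness while remaining smooth, and in that case $\overline Z/F$ is unbounded. On the other hand, we do not claim that the term $m^{-5}t^{-3}$ in \eqref{eq:main} has the best possible form.
\end{enumerate}

\end{document}
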